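\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\title[Maximal totally geodesic surfaces]{Negatively curved manifolds with infinitely many maximal totally geodesic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\begin{abstract}
A totally geodesic submanifold is {\it maximal} if it lies in no larger proper one. Filip, Fisher, and Lowe conjectured that a closed negatively curved manifold is locally symmetric if it has infinitely many closed maximal totally geodesic submanifolds of dimension at least two, or a complete one that is not closed.

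We disprove both conjectures. In each even dimension $n\geq 10$ we construct real-analytic counterexamples that are not homotopy equivalent to closed locally symmetric spaces. The maximal submanifolds are the leaves of a foliated submanifold with dense compact leaves. Leaves of dimension two and four occur, and we show that the only other dimension possible for such a foliation is eight.
\end{abstract}

\maketitle
\setcounter{secnumdepth}{1}

\section{\bf Introduction}

We construct closed negatively curved manifolds that have many totally geodesic submanifolds without being locally symmetric.

Totally geodesic submanifolds of a Riemannian $n$-manifold $M$ are understood to be connected and immersed. One is {\it nontrivial} if its dimension is between $2$ and $n-1$. A complete nontrivial one is {\it maximal} if it is not contained in a complete nontrivial one of larger dimension.

A closed real or complex hyperbolic manifold with infinitely many closed maximal totally geodesic submanifolds is arithmetic \cite{bfms1, bfms2, moma}. In variable curvature, Filip, Fisher, and Lowe \cite{ffl} proved that a closed, real-analytic, negatively curved manifold of dimension $n\geq 3$ with infinitely many closed totally geodesic hypersurfaces has constant curvature. They conjectured that, in any codimension, infinitely many closed maximal totally geodesic submanifolds force a closed negatively curved manifold to be locally symmetric \cite[Conjecture 4.2.1]{ffl}. A companion conjecture in \cite[\S 4.2]{ffl} draws the same conclusion from one maximal submanifold that is not closed. Their notion of maximality only excludes larger {\it closed} submanifolds, so it is implied by ours.

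We call a closed, connected, embedded submanifold $Z\subset M$ {\it $k$-ruled} if $2\leq k<\dim Z$ and $Z$ is given a smooth foliation by $k$-dimensional leaves that are totally geodesic in $M$. The next two theorems, proved in Section \ref{section:closed}, show that both conjectures fail, even for analytic metrics.

\begin{thm}\label{main}
For each even $n\geq 10$ there is a closed, real-analytic, negatively curved $n$-manifold $M$ with a six-dimensional $2$-ruled submanifold $Z$ such that:
\begin{enumerate}
\item the leaves of $Z$ are the only complete nontrivial totally geodesic submanifolds of $M$;
\item the compact leaves are dense in $Z$, and uncountably many leaves are noncompact;
\item $M$ is not homotopy equivalent to a closed locally symmetric space.
\end{enumerate}
In particular, $M$ contains infinitely many closed maximal totally geodesic surfaces, and they are embedded and pairwise disjoint.
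\end{thm}

\begin{thm}\label{main-symmetric}
Let $\K=\C$ and $m\geq 5$, or let $\K=\HH$ and $m$ be sufficiently large. Put $k=\dim_\R\K$. Some closed quotient of the hyperbolic space $\K H^m$ carries real-analytic negatively curved metrics, arbitrarily $C^1$-close to the given metric, with the following properties. They are not locally symmetric, and each has a $k$-ruled submanifold of dimension $3k$ whose compact leaves are dense and all of whose leaves are maximal.
\end{thm}

The dimensions $k$ and $3k$ in these examples are explained by the following restriction.

\begin{thm}\label{main-dimensions}
Let $Z$ be a $k$-ruled submanifold with dense compact leaves in a closed negatively curved manifold. Then $k\in\{2,4,8\}$ and $\dim Z$ is an odd multiple of $k$. In particular, $\dim Z\geq 3k$.
\end{thm}

Theorem \ref{main} also contrasts with Zeghib's finiteness theorem for embedded totally geodesic hypersurfaces \cite[Theorem C]{ze1}. Analogues of the theorem of \cite{ffl} are known for magnetic flows \cite{mrte} and for submanifolds of products transverse to the factors \cite{han}. Zhang \cite{zha} answered a related question from \cite{ffl} with a non-algebraic Anosov flow having infinitely many invariant submanifolds. We know of no earlier counterexample to either Riemannian conjecture.

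One step of our argument adapts an idea of Schmidt and Wolfson \cite{scwo}. They study a three-manifold foliated by geodesics through the ordinary differential equations that hold along the leaves, and they use finite volume and Poincar\'e recurrence to eliminate most solutions. When the planes containing the leaves have curvature $-1$, the surviving solutions have one contracting and one expanding direction. This happens on the unit tangent bundle of a hyperbolic surface, foliated by the lifts of geodesics. We apply a similar recurrence argument to the Jacobi equation along the leaves of a ruled submanifold, and again find equally many contracting and expanding directions. It follows that the geodesics in the leaves are exactly those joining two points of a certain sphere at infinity. This gives Theorem \ref{main-dimensions}, and it is also how we prove maximality. For invariant submanifolds of Anosov systems, the study of such splittings and of the resulting product structure goes back to Ma\~n\'e \cite{ma} and Zeghib \cite{ze2}.

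Our ruled submanifolds are the complex and quaternionic versions of the unit tangent bundle just mentioned: the lines of a closed quotient $B$ of $\K H^2$ lift to a foliation of its projectivized tangent bundle. Starting with a totally geodesic $B\subset M$, we place this bundle at a small distance $\e$ from $B$. An explicit metric, polynomial in $\e$, makes all the lifted lines totally geodesic. Thus the lines are pulled apart and remain totally geodesic, while $B$ does not.

Section \ref{section:structure} treats ruled submanifolds in general and ends with the proof of Theorem \ref{main-dimensions}. The explicit metrics are given in Section \ref{section:model}. In Section \ref{section:closed} they are inserted into closed manifolds.

\section{\bf General structure of ruled submanifolds}\label{section:structure}

Throughout this section $M$ is closed and negatively curved, and $Z\subset M$ is $k$-ruled with dense compact leaves. Since $Z$ is compact, all leaves are complete.

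\subsection{Jacobi fields along the leaves}

Let $\phi_t$ be the geodesic flow on the unit tangent bundle $SM$, with generator $G$. The tangent space $T_vSM$ is the sum of $\R G$ and the space of orthogonal solutions of
$$J''+R(J,\dot\gamma_v)\dot\gamma_v=0$$
along the geodesic $\gamma_v$. This space of solutions is the sum $J^s_v\oplus J^u_v$ of the stable and unstable Jacobi fields. The splitting is continuous and invariant, and $d\phi_t$ contracts $J^s$ and expands $J^u$ exponentially.

Let $S\subset SM$ be the set of unit vectors tangent to leaves. It is a closed connected submanifold of dimension $\dim Z+k-1$, invariant under $\phi_t$ and under $v\mapsto -v$. Write $T_vS=\R G\oplus V_v$ with $V_v\subset J^s_v\oplus J^u_v$.

\begin{lem}\label{splitting}
For every $v\in S$,
\begin{equation}\label{equ:split}
V_v=(V_v\cap J^s_v)\oplus(V_v\cap J^u_v).
\end{equation}
Both summands have dimension $p=\frac12(\dim Z+k-2)$, and $p\geq k$. In particular, $\phi_t$ is an Anosov flow on $S$.
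\end{lem}

\begin{proof}
Suppose first that $\phi_{t_i}v\to v$ with $t_i\to\infty$. Let $K$ be a complement of $V_v\cap J^s_v$ in $V_v$. Every nonzero element of $K$ has a nonzero unstable component. Hence a subsequence of $d\phi_{t_i}K$ converges to a subspace of $J^u_v$ of the same dimension as $K$. This subspace lies in $V_v$, because $V$ is continuous and invariant. Counting dimensions gives (\ref{equ:split}) at $v$.

A compact leaf has finite volume, so Poincar\'e recurrence shows that such vectors $v$ are dense in its unit tangent bundle. They are therefore dense in $S$. Equation (\ref{equ:split}) says that $V_v$ is preserved by the projection onto $J^s_v$ along $J^u_v$. This is a closed condition, so it holds on all of $S$.

A continuous family of projections has constant rank on the connected set $S$, and the map $v\mapsto -v$ exchanges the two summands. Thus they have the same dimension $p$, with $2p+1=\dim S$. Finally, $\dim Z>k$ gives $p>k-1$.
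\end{proof}

\subsection{The sphere at infinity}

Let $\partial$ be the ideal boundary of the universal cover $\widetilde M$. For a set $A$, let $A^{(2)}$ denote the set of ordered pairs of distinct points of $A$. Fix a component $\widetilde Z\subset\widetilde M$ of the preimage of $Z$, and let $\widetilde S$ be the set of unit vectors tangent to its leaves. Put
$$O=\{(\gamma_v(-\infty),\gamma_v(\infty)) : v\in\widetilde S\},\qquad O_\xi=\{\eta:(\xi,\eta)\in O\}.$$
The Hopf homeomorphism $S\widetilde M\cong\partial^{(2)}\times\R$ carries $\widetilde S$ to $O\times\R$. So $O$ is closed in $\partial^{(2)}$, connected, and symmetric.

By Lemma \ref{splitting}, the flow on $\widetilde S$ has its own stable and unstable manifolds. For nearby $v,v'\in\widetilde S$, the local weak unstable manifold of $v$ meets the local weak stable manifold of $v'$ near $v$. In terms of endpoints, this gives the following property.

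\begin{itemize}
\item[(P)] Each point of $O$ has a neighborhood $A\times A'\subset\partial^{(2)}$ such that, if $(\xi,\eta)$ and $(\xi',\eta')$ lie in $O\cap(A\times A')$, then $(\xi,\eta')\in O$. Moreover $\eta,\eta'$ lie in one component of $O_\xi$, and $\xi,\xi'$ lie in one component of $O_{\eta'}$.
\end{itemize}

A strong unstable manifold in $\widetilde S$ is a copy of $\R^p$. If its backward endpoint is $\xi$, then the forward endpoint maps it continuously and injectively to $O_\xi$. This map is open, by the intersection property above with $\xi'=\xi$. The images of these manifolds partition $O_\xi$, so they are its components. Each component is therefore homeomorphic to $\R^p$ and closed in $\partial\setminus\{\xi\}$.

For $(\xi,\eta)\in O$, let $\Lambda(\xi,\eta)$ be the union of $\{\xi\}$ and the component of $O_\xi$ containing $\eta$. It is the one-point compactification of that component, and hence a topological $p$-sphere.

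\begin{thm}\label{sphere}
There is a topological $p$-sphere $\Lambda\subset\partial$ such that $O=\Lambda^{(2)}$.
\end{thm}

\begin{proof}
We first show that $\Lambda(\xi,\eta)=\Lambda(\eta,\xi)$. Let $L$ be the leaf containing the geodesic from $\xi$ to $\eta$. Its ideal boundary $\partial L$ is a $(k-1)$-sphere, and $(\partial L)^{(2)}\subset O$. As $k\geq2$, the complement of a point in $\partial L$ is connected. Hence $\partial L$ lies in both $\Lambda(\xi,\eta)$ and $\Lambda(\eta,\xi)$.

Choose an embedded arc $I\subset\partial L$ from $\xi$ to $\eta$. An arc does not separate a sphere, so $\Omega=\Lambda(\xi,\eta)\setminus I$ is connected. Consider
$$\Omega'=\{\zeta\in\Omega: I\times\{\zeta\}\subset O\}.$$
This set is closed in $\Omega$ and contains the nonempty set $\partial L\setminus I$. To see that it is open, let $\zeta\in\Omega'$. Divide $I$ into consecutive subarcs $I_j$, starting at $\xi$, so that each $I_j\times\{\zeta\}$ lies in a neighborhood as in (P). If $\zeta'\in\Omega$ is close to $\zeta$, then $(\xi,\zeta')\in O$, and (P) gives $I_j\times\{\zeta'\}\subset O$ for each $j$ in turn. Thus $\Omega'=\Omega$.

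In particular, $\Omega$ is a connected subset of $O_\eta$ that meets $\partial L\setminus\{\eta\}$. So $\Lambda(\xi,\eta)=\Omega\cup I\subset\Lambda(\eta,\xi)$. Equality follows by symmetry.

For pairs as in (P) we now have
$$\Lambda(\xi,\eta)=\Lambda(\xi,\eta')=\Lambda(\eta',\xi)=\Lambda(\eta',\xi')=\Lambda(\xi',\eta').$$
Since $O$ is connected, all of these spheres are a single sphere $\Lambda$. Then $O\subset\Lambda^{(2)}$, and $O_\xi=\Lambda\setminus\{\xi\}$ whenever $O_\xi$ is nonempty. As $O$ is symmetric, it follows that $O_\xi$ is nonempty for every $\xi\in\Lambda$.
\end{proof}

By a tubular neighborhood of $Z$ we mean the interior of an embedded closed normal disc bundle.

\begin{cor}\label{trapped}
A complete totally geodesic submanifold of positive dimension that is contained in a tubular neighborhood of $Z$ is contained in a leaf.
\end{cor}

\begin{proof}
It is enough to treat a complete geodesic. A lift $\gamma$ stays at bounded distance from some component $\widetilde Z$. Fix $o\in\widetilde M$. Every point of $\widetilde Z$ lies on a geodesic with endpoints in $\Lambda$. Since ideal triangles are uniformly thin, it is at uniformly bounded distance from a ray joining $o$ to a point of $\Lambda$. As $\Lambda$ is compact, both endpoints of $\gamma$ belong to $\Lambda$. By Theorem \ref{sphere}, the unique geodesic with these endpoints lies in a leaf.
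\end{proof}

\begin{proof}[Proof of Theorem \ref{main-dimensions}]
By Theorem \ref{sphere}, $\widetilde S\cong\Lambda^{(2)}\times\R$ is homotopy equivalent to $S^p$, where $p\geq k$. It is the unit sphere bundle of the rank $k$ bundle $T$ over $\widetilde Z$ tangent to the leaves. The homotopy sequence shows that $\widetilde Z$ is simply connected and that $\pi_k(\widetilde Z)\to\pi_{k-1}(S^{k-1})$ is onto. So $T$ is orientable and pulls back to a bundle over $S^k$ with Euler number $\pm1$. A vector bundle over $S^k$ can have $w_k\neq0$ only if $k\in\{1,2,4,8\}$ \cite{mi}. Hence $k\in\{2,4,8\}$.

Let $c$ be the Euler class of $T$, and let $c^j$ be its last nonzero power. By the Gysin sequence, $c^j$ is the image of a class in $H^{jk+k-1}(\widetilde S)$. Therefore $p=jk+k-1$, and $\dim Z=2p+2-k=(2j+1)k$.
\end{proof}

\section{\bf Model metrics with ruled submanifolds}\label{section:model}

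Let $\K=\C$ or $\HH$, and let $k=\dim_\R\K$. Throughout this section $B$ is a closed connected manifold covered by the hyperbolic plane $\K H^2$, with any constant multiple of the usual metric. A {\it line} is a totally geodesic copy of $\K H^1$ tangent to a one-dimensional $\K$-subspace of a tangent space. Each such subspace is tangent to exactly one line.

\subsection{The bundle of lines}

Let $E$ be the bundle of traceless, symmetric, $\K$-linear endomorphisms of $TB$. It has rank $k+1$ and is preserved by the Levi-Civita connection. Each $e\in E$ is diagonalizable over $\K$ with two opposite eigenvalues. We scale the trace inner product so that
\begin{equation}\label{equ:clifford}
e^2=|e|^2\operatorname{Id}.
\end{equation}
The unit vectors of $E$ correspond, through their $+1$ eigenspaces, to the one-dimensional $\K$-subspaces of $TB$.

For a line $\ell$, let $s_\ell$ be the section of $E$ along $\ell$ that equals $1$ on $T\ell$ and $-1$ on $T\ell^\perp$. It is parallel, because $\ell$ is totally geodesic. For $\e>0$, the images of the sections $\e s_\ell$ foliate the $3k$-dimensional manifold
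$$Z_\e=\{e\in E:|e|=\e\}.$$
A leaf is compact exactly when the corresponding line has cocompact stabilizer in $\pi_1(B)$. We call such lines {\it closed}. A closed line is determined by its stabilizer, which is finitely generated, so there are only countably many.

\subsection{The metrics}

Let $N\to B$ be a Euclidean vector bundle with a metric connection $\nabla^\perp$. It will later be a normal bundle.

\begin{defn}
The bundle $N$ is {\it admissible} if there is an isometric bundle embedding $E\subset N$. When $k=4$, we also require that the orthogonal projection of $\nabla^\perp$ to $E$ be the Levi-Civita connection.
\end{defn}

Assume that $N$ is admissible. Write $N=E\oplus F$ orthogonally, and write points of $N$ as $y=e+z$. Let $D$ be the direct sum of the Levi-Civita connection on $E$ and the projection of $\nabla^\perp$ to $F$. For $X\in TB$, put $\omega_X=\nabla^\perp_X-D_X$. This is a skew-symmetric endomorphism of $N$ that maps $F$ into $E$.

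\begin{lem}\label{algebra}
There are smooth bundle maps $\tau:TB\to E$ and $\kappa:TB\otimes F\to E$ such that $\omega_X$ is the skew-symmetric part of the endomorphism
$$C_X(e+z)=\tau(eX)+\kappa(X,z).$$
\end{lem}

\begin{proof}
The choice $\kappa(X,z)=2\omega_Xz$ gives the two off-diagonal blocks of $\omega_X$. If $k=4$, the remaining block vanishes and we take $\tau=0$. If $k=2$, we need the adjoint $\sigma:E\to TB$ of $\tau$ to satisfy
$$\langle X,\,e\,\sigma(e')-e'\sigma(e)\rangle=2\langle\omega_Xe,e'\rangle\qquad (e,e'\in E).$$
The left side defines a bundle map $\Hom(E,TB)\to\Hom(\bigwedge^2E,TB)$. Both bundles have rank twelve, so it suffices to show that this map is injective.

Let $e_1,e_2,e_3$ be an orthonormal basis of a fiber of $E$. By (\ref{equ:clifford}), these are anticommuting involutions. Suppose that $e_i\sigma(e_j)=e_j\sigma(e_i)$ for $i\neq j$. Multiplying by $e_je_i$ gives $e_j\sigma(e_j)=-e_i\sigma(e_i)$. Three vectors that are pairwise opposite must vanish, so $\sigma=0$.
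\end{proof}

Use $D$ to write a tangent vector to $N$ at $y=e+z$ as a pair $(X,a)$, with projection $X\in TB$ and vertical part $a\in N$. For $\lambda,\e\geq0$, define $g_\e$ by the quadratic form
\begin{equation}\label{equ:metric}
\begin{split}
g_\e={}&|X|^2+\big|a+\tau(eX-\e X)+\kappa(X,z)\big|^2\\
&+\lambda\Big(|eX-\e X|^2+|z|^2|X|^2+|y\wedge a|^2\Big).
\end{split}
\end{equation}
The first line is positive definite, so $g_\e$ is a Riemannian metric on $N$. It depends smoothly on $\e$, including at $\e=0$.

\begin{lem}\label{ruled}
For $\e>0$, the submanifold $Z_\e$ is $k$-ruled in $(N,g_\e)$. This remains true for arbitrary choices of $\tau$, $\kappa$, and the metric and connection on $F$.
\end{lem}

\begin{proof}
Since $g_\e\geq|X|^2$, the projection $N\to B$ does not increase length. A vector tangent to a leaf has $a=0$, $z=0$, and $eX=\e X$, so its length is exactly $|X|$. Therefore the lift by $\e s_\ell$ of a geodesic of $\ell$ has constant speed and is locally minimizing in $N$. Every vector tangent to a leaf is the velocity of such a lift.
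\end{proof}

\begin{lem}\label{curvature}
The zero section $B$ is totally geodesic in $(N,g_0)$. It inherits its given metric, and its normal bundle is $(N,\nabla^\perp)$. If $\lambda$ is large, all sectional curvatures of $g_0$ at points of $B$ are negative.
\end{lem}

\begin{proof}
Take coordinates $x^i$ on $B$, and fiber coordinates $y^\alpha$ given by a local orthonormal frame $\nu_\alpha$ of $N$. Let $\theta_i$ be the connection matrices of $D$. Up to terms of order $|y|^2$, the coefficients $g_{ij}$ are those of $B$, and
$$g_{i\alpha}=\langle(\theta_i+C_i)y,\nu_\alpha\rangle,\qquad g_{\alpha\beta}=\delta_{\alpha\beta}.$$
Along $B$, the Koszul formula gives $\langle\nabla_i\partial_j,\partial_\alpha\rangle=0$. By Lemma \ref{algebra}, it also gives
$$\langle\nabla_i\partial_\beta,\partial_\alpha\rangle=\tfrac12(\partial_\beta g_{i\alpha}-\partial_\alpha g_{i\beta})=\langle(\theta_i+\omega_i)\nu_\beta,\nu_\alpha\rangle.$$
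This proves the first two assertions.

By (\ref{equ:clifford}), the coefficient of $\lambda$ in $g_0$ is $h=|y|^2|X|^2+|y\wedge a|^2$. Its $1$-jet vanishes along $B$. Let $u=(X,a)$ and $w=(Y,b)$ be orthonormal at a point of $B$, and extend them with constant coefficients. Adding $\lambda h$ changes $\sec(u\wedge w)$ by
\begin{multline*}
-\tfrac\lambda2\big(\partial_u^2h(w,w)+\partial_w^2h(u,u)-2\partial_u\partial_wh(u,w)\big)\\
=-\lambda\big(|X\otimes b-Y\otimes a|^2+3|a\wedge b|^2\big).
\end{multline*}
The last bracket is positive unless $u\wedge w$ is tangent to $B$. For $\lambda=0$, planes tangent to $B$ have negative curvature by the Gauss equation. So the bracket has a positive lower bound on the compact set of planes over $B$ whose curvature for $\lambda=0$ is nonnegative. The last assertion follows.
\end{proof}

\section{\bf Closed manifolds with ruled submanifolds}\label{section:closed}

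We keep the notation of Section \ref{section:model}.

\subsection{Inserting the model}

Two approximation results are needed. The first is due to Murphy and Wilhelm \cite{muwi}.

\begin{thm}[Murphy--Wilhelm]\label{generic}
On a closed manifold of dimension at least four, the smooth metrics with no nontrivial totally geodesic submanifold, complete or not, are dense in the $C^2$ topology.
\end{thm}

For the second, recall that real-analytic manifolds embed analytically in Euclidean space \cite{gr}. Consequently smooth maps and sections can be $C^\infty$-approximated by analytic ones, smooth vector bundles have analytic structures, and Cartan's Theorems A and B hold \cite{ca}.

\begin{lem}\label{analytic}
Let $Z$ be a closed analytic submanifold of a closed analytic manifold $M$, and let $g$ be a smooth metric that is analytic near $Z$. Then $g$ is a $C^\infty$-limit of analytic metrics having the same $1$-jet as $g$ along $Z$.
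\end{lem}

\begin{proof}
The ideal sheaf $\mathcal I$ of $Z$ is coherent. By Theorem A and compactness, it is generated by finitely many global analytic functions $f_i$. By Theorem B, there is a global analytic symmetric tensor $b$ that agrees with $g$ modulo $\mathcal I^2$ along $Z$. A partition of unity gives $g=b+\sum f_if_jb_{ij}$ with smooth symmetric tensors $b_{ij}$. Now approximate the $b_{ij}$ by analytic symmetric tensors.
\end{proof}

\begin{thm}\label{insert}
Let $(M,\bar g)$ be closed and negatively curved. Let $B\subset M$ be an embedded totally geodesic submanifold as in Section \ref{section:model}, whose normal bundle is admissible and whose closed lines are dense in the space of lines. Then $\bar g$ is a $C^1$-limit of real-analytic negatively curved metrics for which:
\begin{enumerate}
\item there is a $k$-ruled submanifold $Z$, isomorphic as a foliated manifold to $Z_1$;
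\item every complete nontrivial totally geodesic submanifold lies in a leaf of $Z$.
\end{enumerate}
\end{thm}

\begin{proof}
Give $M$ an analytic structure. Let $N$ be the normal bundle of $B$, and fix $\lambda$ as in Lemma \ref{curvature}. We make four changes of metric, each arbitrarily small in $C^1$.

\medskip
{\bf Step 1: inserting $g_0$.} This step is an instance of Gromov's local flexibility principle; see \cite{baha}. The normal exponential maps of $g_0$ and $\bar g$ give a diffeomorphism $\Theta$ from a neighborhood of $B$ in $N$ to a neighborhood of $B$ in $M$. We use it to regard $g_0$ as a metric near $B$ in $M$.

In Fermi coordinates about a totally geodesic submanifold, the $1$-jet of the metric along the submanifold is determined by the induced metric and the normal connection. By Lemma \ref{curvature}, $g_0$ and $\bar g$ therefore have the same $1$-jet along $B$. At points of $B$, the curvature tensor of $(1-t)\bar g+tg_0$ is then the corresponding convex combination of their curvature tensors. Hence these metrics, for $0\leq t\leq1$, have uniformly negative curvature on a fixed neighborhood of $B$.

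Let $r$ be the distance to $B$. Choose a smooth $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\delta>0$, put
$$\chi_\delta=\chi\Big(\frac{\log r}{\log\delta}\Big),\qquad g'=\bar g+\chi_\delta\,(g_0-\bar g).$$
Then $g'=g_0$ for $r\leq\delta^2$, and $g'=\bar g$ for $r\geq\delta$. We have
$$r|\nabla\chi_\delta|+r^2|\nabla^2\chi_\delta|=O(|\log\delta|^{-1}),\qquad |g_0-\bar g|+r|\nabla(g_0-\bar g)|=O(r^2).$$
So the $2$-jet of $g'$ at a point $x$ with $r(x)\leq\delta$ differs by $O(|\log\delta|^{-1})$ from that of $(1-t)\bar g+tg_0$, where $t=\chi_\delta(x)$. For small $\delta$, the metric $g'$ is negatively curved and $C^1$-close to $\bar g$. Fix such a $\delta$.

\medskip
{\bf Step 2: separating the lines.} Choose a cutoff function $\psi$ that is supported in $\{r<\delta^2\}$ and equals $1$ near $B$. Give $F$ an analytic structure. In (\ref{equ:metric}), replace $\tau$, $\kappa$, and the metric and connection on $F$ by analytic approximations, and take $\e>0$ small. Replace $\Theta$, on a neighborhood of the preimage of the support of $\psi$, by a nearby analytic embedding $\Theta'$.

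The push-forward $\hat g_\e$ of the resulting metric by $\Theta'$ is analytic. On the support of $\psi$, it is as $C^\infty$-close to $g'$ as we wish. Hence
$$g''=g'+\psi\,(\hat g_\e-g')$$
is negatively curved. It equals $\hat g_\e$ near the analytic submanifold $Z=\Theta'(Z_\e)$, which is $k$-ruled by Lemma \ref{ruled}.

\medskip
{\bf Step 3: perturbing away from $Z$.} Fix a tubular neighborhood $U$ of $Z$. Fix also a cutoff function $\psi'$ that vanishes near $Z$ and equals $1$ near $M\setminus U$. By Theorem \ref{generic}, there is a metric $g^*$, arbitrarily $C^2$-close to $g''$, with no nontrivial totally geodesic submanifold. Then
$$g'''=g''+\psi'(g^*-g'')$$
is negatively curved and equals $g''$ near $Z$. None of its nontrivial totally geodesic submanifolds meets $M\setminus U$.

\medskip
{\bf Step 4: analytic approximation.} By Lemma \ref{analytic}, there are analytic metrics $g^{(i)}\to g'''$ in $C^\infty$ with the same $1$-jet as $g'''$ along $Z$. The second fundamental forms of the leaves depend only on this $1$-jet. So for large $i$, the metric $g^{(i)}$ is negatively curved and satisfies (1).

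We claim that, for large $i$, no complete nontrivial totally geodesic submanifold of $g^{(i)}$ meets the compact set $M\setminus U$. Otherwise, after passing to a subsequence, there are tangent spaces $P_i$ of such submanifolds converging to a subspace $P\subset T_xM$ of the same dimension, with $x\notin U$. The restrictions of the exponential maps of $g^{(i)}$ to $P_i$ converge smoothly near the origin. Thus $\exp_x(P)$ is totally geodesic for $g'''$ near $x$, contrary to Step 3.

For large $i$, every complete nontrivial totally geodesic submanifold therefore lies in $U$. The compact leaves of $Z$ are dense, so Corollary \ref{trapped} gives (2).
\end{proof}

\subsection{Arithmetic manifolds}

Let $\mathcal O\subset\K$ be the ring generated over $\Z[\sqrt2]$ by $i$ if $\K=\C$, and by the standard imaginary units if $\K=\HH$. For $m\geq3$, consider the Hermitian form
$$-\sqrt2\,|x_0|^2+|x_1|^2+\dots+|x_m|^2.$$
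For $j\geq2$, let $\Gamma_j$ be the group of invertible matrices over $\mathcal O$ that preserve this form and are congruent to the identity modulo $2^j$. It is torsion-free by Minkowski's lemma. The Galois conjugate form is definite, so $M_j=\Gamma_j\backslash\K H^m$ is a closed manifold \cite{bohc}.

For $l<m$, the involution that changes the signs of $x_{l+1},\dots,x_m$ normalizes $\Gamma_j$. The image of $\K H^l$ is a component of its fixed set in $M_j$, and so is closed, embedded, and totally geodesic. Let $B_j\subset Y_j$ be the images of $\K H^2$ and $\K H^{m-1}$. A line of $\K H^2$ spanned by two vectors of $\mathcal O^3$ is closed, again by \cite{bohc}. Since $\mathbb Q\mathcal O$ is dense in $\K$, the closed lines of $B_j$ are dense. The same holds in every finite cover of $B_j$.

\begin{lem}\label{admissible-C}
Let $\K=\C$. A bundle $N\to B$ of rank at least seven is admissible. A bundle of rank six becomes admissible on any connected cover of $B$ of even degree.
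\end{lem}

\begin{proof}
Let $N$ have rank $q$. Isometric embeddings $E\to N$ are the sections of a bundle over the four-manifold $B$ whose fiber is the Stiefel manifold $V_3(\R^q)$. This fiber is $(q-4)$-connected, so a section exists if $q\geq7$. If $q=6$, then $\pi_3(V_3(\R^6))=\Z/2$, and the only obstruction lies in $H^4(B;\Z/2)$. It pulls back to zero under a connected cover of even degree.
\end{proof}

The groups $\Gamma_2/\Gamma_j$ are finite $2$-groups, and $\bigcap_j\Gamma_j$ is trivial. We deduce the following.
\begin{itemize}
\item[($*$)] If $B\to B_2$ is a finite connected cover and $j$ is large, then every component of the pull-back of $M_j\to M_2$ to $B$ has even degree over $B$.
\end{itemize}

\begin{lem}\label{admissible-H}
Let $\K=\HH$. For all sufficiently large $m$, the normal bundle of $B_2$ in $M_2$ is admissible.
\end{lem}

\begin{proof}
An element of $\Gamma_2$ that preserves $\HH H^2$ is block diagonal. Its second block is integral and preserves a totally definite form, so it has finite order. Being congruent to the identity modulo $4$, this block is trivial. Each of the coordinates $x_3,\dots,x_m$ therefore determines a $\pi_1(B_2)$-invariant copy of $\HH H^3$. It follows that $N=Q\otimes\R^{m-2}$ with the product connection, where $Q$ is the rank four normal bundle of $B_2$ in one of these copies.

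We use the theorem of Narasimhan and Ramanan \cite{nara}: a Euclidean bundle with a metric connection embeds isometrically in a trivial bundle $\R^q$ so that its connection is the projection of the trivial one, and $q$ depends only on the rank and on the dimension of the base. For large $m$, this gives such an embedding $\iota:Q\otimes E\to\R^{m-2}$.

Let $f_1,\dots,f_4$ be an orthonormal basis of a fiber of $Q$. The map
$$E\to Q\otimes Q\otimes E,\qquad e\mapsto\tfrac12\sum f_i\otimes f_i\otimes e$$
is well defined, parallel, and isometric. Its composition with $\operatorname{Id}\otimes\iota$ is the required embedding.
\end{proof}

\subsection{Branched covers}

Let $\K=\C$, with holomorphic sectional curvature $-4$. We use the following results of Stover--Toledo and Zheng; see \cite[Theorem 1.5 and \S5]{stto} and \cite{zhe}.

\begin{thm}[Stover--Toledo, Zheng]\label{branched}
Let $M'$ be a closed complex hyperbolic manifold of complex dimension at least two, and let $Y'\subset M'$ be a nonempty, smooth, totally geodesic divisor.
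\begin{enumerate}
\item If $M'$ is defined by a congruence arithmetic lattice of simple type, such as $\Gamma_2$, then some finite cover of $M'$ has a double cover branched along the preimage of $Y'$.
\item A double cover of $M'$ branched along $Y'$ is not homotopy equivalent to a closed locally symmetric space.
\end{enumerate}
\end{thm}

These covers carry negatively curved metrics \cite{mosi, zhe}. We need to know the metric on the ramification divisor, so we include a version of the construction.

\begin{lem}\label{branched-metric}
A double cover of $M'$ branched along $Y'$ has a negatively curved metric in which the ramification divisor is totally geodesic and homothetic to $Y'$.
\end{lem}

\begin{proof}
Let $g_Y$ be the metric of $Y'$, and let $\vartheta$ be the connection form of its unit normal bundle. Then $d\vartheta$ is twice the K\"ahler form of $Y'$. For a positive function $f(t)$, consider the K\"ahler metric
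\begin{equation}\label{equ:calabi}
t\,g_Y+\frac{dt^2}{4tf}+tf\,\vartheta^2.
\end{equation}
The metric of $M'$ near $Y'$ has this form, with $f=t-1$ and $t=\cosh^2d(\cdot,Y')$.

Write (\ref{equ:calabi}) as $h^2g_Y+dr^2+v^2\vartheta^2$, and let dots denote derivatives in $r$. Then $h^2=t$, $\dot h^2=f$, and $v=h\dot h$. Let $P$ be the complex line spanned by $\partial_r$, and let $X\in P^\perp$ be a unit vector. The Jacobi, Gauss, and O'Neill formulas give
\begin{gather*}
\sec(\partial_r\wedge X)=-\frac{\ddot h}{h}=-f',\qquad \sec(P)=-\frac{\ddot v}{v}=-4f'-2tf'',\\
\sec(X\wedge iX)=-\frac{4}{h^2}-\frac{3v^2}{h^4}-\frac{\dot h^2}{h^2}=-\frac{4(1+f)}{t}.
\end{gather*}
The curvature tensor is K\"ahler and invariant under the unitary group of $P^\perp$, so these three numbers determine it. For a complex subspace $W$, let $R_W$ be the curvature tensor of constant holomorphic curvature $-4$ on $W$, composed with the orthogonal projection to $W$. Then
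$$R=f'\,R_{P\oplus P^\perp}+\tfrac12tf''\,R_P+\Big(\frac{1+f}{t}-f'\Big)R_{P^\perp}.$$
Thus the sectional curvature is negative if $0<f'\leq1$, $f''\geq0$, and $f\geq t-1$.

Take $t_0<1$ close to $1$. The graphs of $(t-t_0)/(2t_0)$ and $t-1$ cross slightly to the right of $t=1$. Let $f$ be a convex smoothing of the maximum of these two functions on $[t_0,\infty)$, differing from the maximum only near the crossing. It satisfies the three conditions above. Use (\ref{equ:calabi}) with this $f$ near the ramification divisor, and use the pulled-back metric elsewhere.

Near $t=t_0$ we have $h=\sqrt{t_0}\cosh(r/\sqrt{2t_0})$. So $h$ is even, $v$ is odd, and $\dot v(0)=\frac12$. Since $\vartheta$ has period $4\pi$ in the double cover, the metric extends smoothly across the divisor. The divisor is the fixed set of the isometric rotations of the normal discs, so it is totally geodesic. Its metric is $t_0g_Y$.
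\end{proof}

The two existence theorems now follow.

\begin{proof}[Proof of Theorem \ref{main}]
Let $n=2m$ with $m\geq5$. By Theorem \ref{branched}(1), there is a double cover $M$ of a finite cover of $M_2$, branched along the preimage of $Y_2$. Give $M$ the metric of Lemma \ref{branched-metric}. A component $B$ of the preimage of $B_2$ lies in the ramification divisor. It is embedded, totally geodesic, and homothetic to a finite cover of $B_2$. Its closed lines are dense.

The normal bundle of $B$ has rank $2m-4$, so it is admissible for $m\geq6$ by Lemma \ref{admissible-C}. If $m=5$, replace $M$ by a component of the pull-back of $M_j\to M_2$ for large $j$, and replace $B$ by a component of its preimage. The new $M$ is again a branched double cover of the same kind. The new normal bundle is admissible by ($*$) and Lemma \ref{admissible-C}.

Now apply Theorem \ref{insert}. Since the leaves are surfaces, a complete nontrivial totally geodesic submanifold contained in a leaf is that leaf. This proves (1). Assertion (2) holds because the closed lines are dense and countable. Assertion (3) is Theorem \ref{branched}(2).
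\end{proof}

\begin{proof}[Proof of Theorem \ref{main-symmetric}]
By Lemma \ref{admissible-C} and ($*$), or by Lemma \ref{admissible-H}, the normal bundle of $B_j$ in $M_j$ is admissible for some $j$. Theorem \ref{insert} gives the metrics, and its assertion (2) shows that every leaf is maximal. A closed negatively curved locally symmetric space has a complete totally geodesic surface through every point. These metrics have none through the points outside $Z$, so they are not locally symmetric.
\end{proof}

Our examples leave the conjectures of \cite{ffl} undecided when $n<10$ or $n$ is odd. We also do not know whether the case $k=8$ of Theorem \ref{main-dimensions} occurs. The lines of the Cayley hyperbolic plane are the natural candidates, but we know of no closed negatively curved manifold that contains a closed quotient of this plane as a proper totally geodesic submanifold.

\end{document}
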